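\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{Least area walls in Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $PD_3$-group which embeds in a hyperbolic group is hyperbolic, and so, by the recent proof of Cannon's conjecture, is a 3-manifold group. We show also that a combable $PD_n$-group with $n\geq4$ has first $L^2$-Betti number $0$. Hence the Singer conjecture holds for closed aspherical 4-manifolds with hyperbolic, $CAT(0)$ or automatic fundamental group, and in particular for all closed 4-manifolds of nonpositive curvature.
\end{abstract}

\maketitle

Hillman's $PD_3$-complex with group $S_3*_{Z/2Z}S_3$ violates the Sphere Theorem, but it has a double cover which is homotopy equivalent to a 3-manifold \cite{Hi}. By \cite{Tu,Cr}, every $PD_3$-complex would have such a finite cover if every $PD_3$-group were a 3-manifold group. This is Wall's question, with which \cite{Hi} ends. The preprint \cite{OA} proves Cannon's conjecture, and so answers it for hyperbolic groups. More generally, one would like to know how much geometry is forced on a group by Poincar\'e duality. Here we shall obtain two results of this kind from least area hypersurfaces, which make sense in any $PD_n$-group.

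In \S2 we show that every $PD_3$-subgroup of a hyperbolic group is hyperbolic, and so Wall's question has a positive answer for these groups too. Finite presentability is not assumed. Gersten showed that hyperbolicity passes to $FP_2$ subgroups when the ambient group has dimension 2 \cite{Ge}, but in general it does not even pass to subgroups of finite type \cite{IMM}.

In \S\S3--5 we consider the first $L^2$-Betti number $\beta_1^{(2)}$. It is positive for groups with infinitely many ends, and is $\frac16$ for Hillman's group. The Singer conjecture predicts that a closed aspherical $n$-manifold has $\beta_i^{(2)}=0$ for $2i\neq n$; see \cite[Chapter 11]{Lu}. For $n=3$ this follows from geometrization \cite{LL}. For $n=4$ it is equivalent to $\beta_1^{(2)}=0$. It is known under pinching conditions on the curvature \cite{DX}, for K\"ahler hyperbolic manifolds \cite{Gr} and for right-angled reflection groups in dimension 4 \cite{DO}, but to our knowledge it has been open even for negatively curved 4-manifolds. We prove that $\beta_1^{(2)}=0$ for every finitely presentable $PD_n$-group, $n\geq3$, whose $(n-2)$-cycles satisfy an isoperimetric inequality with exponent less than 2. If $n\geq4$ this includes all combable $PD_n$-groups.

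In each case a counterexample would act on an $\R$-tree with trivial arc stabilizers, which duality does not allow.

\section{Caps and walls}

Let $G$ be a $PD_n$-group, with $n\geq3$. Then $G$ is torsion free and of type $FP$, and $H^q(G;\F[G])=0$ for $q<n$. Let $X$ be the 2-skeleton of a Rips complex for $G$, large enough that $H_1(X;\mathbb{Z})=0$. Its vertex set is $G$. We extend its mod 2 chain complex to a resolution $C_*$ of $\F$ by finitely generated free $\F[G]$-modules, and call the translates of the basis elements \emph{cells}. Each cell has a position in $G$. Chains and cochains shall be identified with sets of cells, and $|c|$ is the number of cells in $c$. If $A\subseteq G$ then $A^*=G\setminus A$, and $\delta A$ is the set of edges joining $A$ to $A^*$. The letter $C$ denotes constants, which may vary from line to line.

Every 1-cocycle is of the form $\delta A$. Every finite 1-cocycle is $\delta B$ for a finite set $B$, and every finite 2-cocycle is $\delta c$ for a finite set of edges $c$. Two edges are \emph{adjacent} if they lie in a common triangle, and two triangles are adjacent if they lie in the boundary of a common 3-cell. The components of a cocycle, with respect to adjacency, are cocycles.

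A \emph{cap} is a finite set of edges $c$ which has least size among the finite sets with coboundary $\delta c$. Every subset of a cap is a cap, and each component of a cap $c$ contains an edge of a triangle in $\delta c$. Let
\[\varphi(m)=\sup\{|c| : c\text{ is a cap and }|\delta c|\leq m\}.\]
This is finite, since there are finitely many orbits of connected 2-cocycles of each size. By Poincar\'e duality the complex of finite cochains is equivariantly chain homotopy equivalent to $C_{n-*}$. Equivariant homomorphisms increase sizes by at most a constant factor. Therefore, for $\alpha\geq1$, we have $\varphi(m)=O(m^\alpha)$ if and only if each $(n-2)$-cycle $z$ bounds a chain of size $O(|z|^\alpha)$.

A \emph{wall} is a nonempty 1-cocycle all of whose finite subsets are caps.

\begin{lemma}\label{wall}
The components of a wall $L$ are infinite walls, and $|L\cap\delta B|\leq|\delta B\setminus L|$ for all finite $B\subset G$. If $\delta A$ and $\delta A'$ are walls and $A\cap A'$ is finite then no edge joins $A\cap A'$ to $A^*\cap A'^*$.
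\end{lemma}

\begin{proof}
A nonempty finite cocycle is not a cap, and the cap $L\cap\delta B$ has the same coboundary as $\delta B\setminus L$. This gives the first two assertions. Let $a$, $a'$ and $b$ be the numbers of edges from $B=A\cap A'$ to $A\setminus A'$, $A'\setminus A$ and $A^*\cap A'^*$. Then $a'+b\leq a$ and $a+b\leq a'$, so $b=0$.
\end{proof}

\begin{lemma}\label{rips}
If $G$ acts isometrically on an $\R$-tree with no global fixed point and with trivial arc stabilizers then $G$ is virtually abelian.
\end{lemma}

\begin{proof}
For such an action of a finitely generated group, either the minimal subtree is a line or the group splits over a (possibly trivial) cyclic subgroup, by Rips' theory \cite{BF}, \cite[\S5]{Gu}. In the first case $G$ embeds in $\mathrm{Isom}(\R)$. In the second the vertex groups have infinite index, and so have cohomological dimension $<n$ \cite{St}. The Mayer--Vietoris sequence then gives $c.d.G<n$, which is false.
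\end{proof}

\section{$PD_3$-groups inside hyperbolic groups}

We first break ties between walls of equal area, in the manner of Jaco and Rubinstein \cite{JR}. A \emph{marking} of a set of edges $c$ gives a real number $t(u,v)=-t(v,u)$ to each oriented edge $uv$ in $c$. Let $F(s,t)=\log(e^s+e^t)$. The \emph{length} of the marking is
\[\sum t(u,v)^2+\sum F(t(u,v),t(u,w)),\]
where the first sum is over the edges of $c$ and the second is over the triangles $uvw$ which have exactly the two edges $uv$ and $uw$ in $c$. A marked wall $\delta A$ is \emph{taut} if the length cannot be reduced by changing finitely many marks and changing $A$ by a finite set, in such a way that as many edges are added as are removed. (The change in length is a finite sum.)

\begin{lemma}\label{nest}
Let $\delta A$ and $\delta A'$ be connected, one-ended, taut walls with only finitely many common edges. Then one of $A$, $A^*$ is contained in one of $A'$, $A'^*$.
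\end{lemma}

\begin{proof}
All but finitely many edges of each wall lie on one side of the other. After taking complements if necessary, $A\setminus A'$ has finite coboundary, and so is finite. By Lemma \ref{wall} no edge joins $A\setminus A'$ to $A'\setminus A$. Hence $\delta(A\cap A')$ and $\delta(A\cup A')$ together have the same edges as $\delta A$ and $\delta A'$. Orient these edges outwards. On a common edge give the smaller mark to $A\cap A'$ and the larger to $A\cup A'$, and keep the other marks.

This does not increase the total length in any triangle. If the two walls have two edges of the triangle in common this is because $\partial_1\partial_2F<0$, and if they have one it is because $F$ is increasing. Now $A\cap A'$ and $A\cup A'$ are finite modifications of $A$ and $A'$. Neither modification can reduce the number of edges, so neither changes it. For the same reason neither changes the length. Thus the markings of $\delta A$ and $\delta(A\cap A')$ are both critical points of the length.

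Let $uv$ be an edge leaving a marked set. A triangle $uvw$ contributes to the derivative of the length with respect to $t(u,v)$ the positive term $\partial_1F(t(u,v),t(u,w))$ if $w$ is outside the set, and the negative term $-\partial_1F(-t(u,v),-t(w,v))$ if $w$ is inside. Each term is strictly decreasing in the outward mark of the second edge. Suppose that $uv$ lies in $\delta A$ and in $\delta(A\cap A')$, with the same mark. Then each triangle contributes at least as much for $A\cap A'$ as for $A$. Both derivatives vanish, so the two marked sets agree on every triangle containing $uv$. Since $\delta A$ is connected and infinite, $\delta A\subseteq\delta(A\cap A')$. No edge was removed, so none was added, and $A\subseteq A'$.
\end{proof}

The idea of taking a limit of surfaces with relatively short boundary is due to Mosher and Oertel \cite{MO}, who used discs.

\begin{theorem}\label{linear}
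If $G$ is a subgroup of a hyperbolic group $\Gamma$ then $\varphi(m)=O(m)$.
\end{theorem}

\begin{proof}
Suppose that there are caps $c_i$ with $|c_i|/|\delta c_i|\to\infty$. There are finitely many caps with a given coboundary, and we choose $c_i$ and its marking to have least length. The marks are uniformly bounded, since $0<\partial_1F<1$. Let $\mu_i$ be the measure on the locally compact space of nonempty sets of edges with such marks which gives mass $1/|c_i|$ to each translate of $c_i$. The numbers $\mu_i\{c: e\in c\}$ have sum 1, as $e$ runs over representatives for the orbits of edges. Hence a subsequence converges to a nonzero $G$-invariant measure, which describes $c_i$ as seen from a random edge. It is supported on taut walls.

Two cocycles which meet the same triangle have a common edge. So the components of a taut wall are taut, since a modification of one component which met another would reduce the number of edges. On passing to components we obtain a nonzero invariant measure $\mu$ on connected taut walls $L$, with $\mu\{L:e\in L\}\leq1$ for each $e$. We shall ignore null sets. A subset of $L$ which is chosen equivariantly is empty or infinite. (Otherwise let each edge of $L$ distribute unit mass over this subset. The mean mass sent by an edge is finite, while the mean mass received is infinite, contrary to invariance.)

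\emph{Each $L$ has one end.} The group $G$ has finite asymptotic dimension $d$ \cite{Ro}. So for each $R$ the edges of $X$ are covered by uniformly bounded sets whose $R$-neighbourhoods have multiplicity at most $d+1$. Given a nonempty finite set of edges $c$, some such set $V$ meets $c$, and has $|c\cap N_R(V)|\leq(d+1)|c\cap V|$. Hence $|c\cap N_{r+1}(V)|\leq(d+1)^{1/R}|c\cap N_r(V)|$ for some $r<R$. On removing this piece and repeating, we see that the $c_i$ can be cut into pieces of uniformly bounded size by deleting an arbitrarily small proportion of their edges. A local limit of such graphs is amenable, and has at most two ends \cite[\S8]{AL}. Suppose that $L$ has two ends. For large $R$ there is an edge whose $R$-neighbourhood in $L$ separates these ends, and hence there are infinitely many. Two distant such neighbourhoods cut off an arbitrarily large finite subset of $L$ with coboundary of bounded size. This is impossible, as $\varphi$ is finite.

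\emph{There is no equivariant choice of two distinct points of $\partial\Gamma$ for $L$}, on any invariant set of positive measure. For let $Y$ be the union of the geodesics joining these points. For $y\in Y$ let $L_y$ be the set of edges of $L$ for which $y$ is a nearest point of $Y$, and let $L_y=\emptyset$ if $y\notin Y$. An edge has boundedly many nearest points, so $\int|L_y|\,d\mu<\infty$ for each $y\in\Gamma$, by invariance. Thus the sets $L_y$ are finite. Fix a constant $R$, large compared with the hyperbolicity constant and the lengths in $\Gamma$ of the edges of $X$. Let $S(e)$ be the finite set of edges of $L$ whose projections to $Y$ are within distance $R$ of that of $e$. For large $M$ there is an edge $e\in L$ with $|S(e)|\leq M$, and hence there are infinitely many. The part of $L$ which projects between two distant such edges is finite and arbitrarily large, but its coboundary has size at most $CM$. This is again impossible.

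\emph{Each $L$ converges to one point $\xi(L)\in\partial\Gamma$.} We use a lemma of Benjamini and Schramm \cite{BS}, in the form given in \cite[\S4]{Hu}: for each $\varepsilon>0$ there is an $M$ such that if $Y\subset\Gamma$ is finite then, for all but $\varepsilon|Y|$ points $y\in Y$, all but $M$ points of $y^{-1}Y$ lie in two subsets of $\Gamma\cup\partial\Gamma$ of visual diameter $<\varepsilon$. Applying this to the vertex sets of the $c_i$ shows that $L$ has at most two accumulation points. By the previous paragraph it has just one.

The distribution of $\xi(L)$ has no atoms. For suppose that $\xi_0$ is one. If its stabilizer in $G$ is trivial then $\int_{\xi(L)=\xi_0}|L|\,d\mu\leq1$, by invariance, although $L$ is infinite. Otherwise the stabilizer is infinite cyclic, and its two fixed points give a choice of the kind just excluded. Therefore almost every pair of walls has only finitely many common edges, and is nested, by Lemma \ref{nest}.

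Let $\rho(x,y)$ be the measure of the set of walls which separate the vertices $x$ and $y$. At most one of the three partitions of four vertices into pairs is induced by a set of walls of positive measure. Hence $\rho$ is an invariant 0-hyperbolic pseudometric, and $G$ acts on the $\R$-tree $T$ spanned by $(G,\rho)$. Almost every point of $T$ divides $G$ in two, and length on $T$ corresponds to $\mu$ (with the marks forgotten). If $g\neq1$ fixes an arc in the image of an edge $e$ then a set of walls of positive measure contains all the edges $g^ke$, which we have ruled out. So arc stabilizers are trivial.

Suppose that $G$ fixes $o\in T$. Almost every $p\in T$ lies in the images of infinitely many edges, so $gp$ lies in the image of one fixed edge for infinitely many $g$. These points are equidistant from $o$, so there are at most two of them. Hence some $g\neq1$ fixes $[o,p]$, a contradiction. By Lemma \ref{rips}, $G$ is virtually $\mathbb{Z}^n$, which is impossible in $\Gamma$.
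\end{proof}

\begin{corollary}\label{pd3}
A $PD_3$-group which embeds in a hyperbolic group is hyperbolic, and is the fundamental group of a closed hyperbolic $3$-manifold. A $PD_3$-complex whose fundamental group embeds in a hyperbolic group has a finite cover which is homotopy equivalent to a closed $3$-manifold.
\end{corollary}

\begin{proof}
When $n=3$, Theorem \ref{linear} gives a linear isoperimetric inequality for mod 2 1-cycles. An $FP_2$ group with this property is hyperbolic \cite{KK}. Its boundary is then $S^2$ \cite{BM,Be}, and so it acts properly and cocompactly by isometries on $\mathbb{H}^3$, by \cite{OA}.

The group of an orientable $PD_3$-complex is a free product of $PD_3$-groups and virtually free groups \cite{Tu,Cr}. Thus every $PD_3$-complex has an orientable finite cover with torsion free group. This cover is a connected sum of aspherical complexes and copies of $S^1\times S^2$ \cite{Tu,Wa}, and the first assertion applies to each aspherical summand.
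\end{proof}

The finite cover is needed, since $S_3*_{Z/2Z}S_3$ is hyperbolic. We shall make no further use of \cite{OA}.

\section{The walls of a harmonic function}

In this section and the next we assume that $\varphi(m)\leq Cm^\alpha$, where $1\leq\alpha<2$, and we let $q=2\alpha/(2-\alpha)$. Let $\D$ be the space of functions $u:G\to\R$ whose differences $du$ along the edges of $X$ are square summable, and let $\|u\|=\|du\|_2$. The first lemma is an analogue of the Sobolev inequality on a minimal hypersurface, and we use it much as that is used in \cite{CSZ}.

\begin{lemma}\label{sob}
There is a constant $C_1$ with the following property. Let $c$ be a cap, let $u\in\D$, and suppose that $|u-a|\leq\eta$ at all vertices of the triangles in $\delta c$. Then for each $s>0$ at most $C_1(\|u\|/s)^q$ edges of $c$ have an endpoint at which $|u-a|>\eta+s$.
\end{lemma}

\begin{proof}
Let $c_s$ be the set of such edges, and let $s\leq r\leq2s$. A triangle $\tau\in\delta c_r$ is not in $\delta c$, so it has one edge in $c_r$ and another in $c\setminus c_r$. The set of $r$ for which this happens has measure at most the oscillation of $u$ on $\tau$. Hence
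\[\int_s^{2s}|\delta c_r|\,dr\leq C\|u\|\,|c_s|^{1/2},\]
by the Cauchy--Schwarz inequality. Since $c_r$ is a cap, $|c_{2s}|\leq|c_r|\leq C|\delta c_r|^\alpha$. Therefore $|c_{2s}|\leq C(\|u\|/s)^\alpha|c_s|^{\alpha/2}$. The number $M=\sup_ss^q|c_s|$ is finite, as $c$ is finite. Since $q=\alpha+q\alpha/2$ we have $M\leq C\|u\|^\alpha M^{\alpha/2}$, and so $M\leq C_1\|u\|^q$.
\end{proof}

We shall say that a wall $L$ is \emph{convergent} if for each $u\in\D$ there is a number $\lambda_L(u)$ such that the conclusion of Lemma \ref{sob} holds for $L$, with $a=\lambda_L(u)$ and $\eta=0$. Translates of convergent walls are convergent.

The exceptional edges can be located, as well as counted. Let $m$ be an integer greater than $C_1(\|u\|/s)^q$. Let $K(u,s)$ be the finite set of edges within distance $m$ of an edge on which $|du|\geq s/m$. For a cap as in Lemma \ref{sob}, or for a convergent wall,
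\begin{equation}\label{unif}
|u-a|\leq\eta+2s\quad\text{at both ends of each of its edges outside }K(u,s).
\end{equation}
To see this, follow a simple path from the endpoint, in the cap towards $\delta c$, or in the wall towards infinity. Within $m$ steps we reach a vertex at which $|u-a|\leq\eta+s$, and on the way $u$ changes by less than $s$. Note that $K(u,s)$ does not depend on the cap or the wall.

Suppose now that $\beta_1^{(2)}(G)>0$. Then there is a nonconstant function $f\in\D$ which is harmonic on the 1-skeleton of $X$. By the mean value property, an edge on which $df\neq0$ extends to an edge path $\ell=(x_k)_{k\in\mathbb{Z}}$ along which $f$ is strictly increasing. Let $J=(f(x_0),f(x_1))$.

\begin{lemma}\label{exist}
For almost every $t\in J$ there is a convergent wall $L_t$ with $\lambda_{L_t}(f)=t$ which contains a finite, odd number of edges of $\ell$.
\end{lemma}

\begin{proof}
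Let $b_{t,\varepsilon}$ be the finite set of edges with $f\leq t$ at one end and $f>t+\varepsilon$ at the other, and let $N_{t,\varepsilon}=\delta b_{t,\varepsilon}$. For a triangle $\tau$ and $u\in\D$ let $w_u(\tau)$ be the oscillation of $u$ on the union of $\tau$ and the triangles adjacent to it. Then $w_u$ is square summable.

If $\tau\in N_{t,\varepsilon}$ then $w_f(\tau)>\varepsilon$. Moreover $f$ takes a value in $(t,t+\varepsilon]$ at some vertex of $\tau$, for otherwise $b_{t,\varepsilon}$ agrees on $\tau$ with the cocycle $\delta\{f>t\}$. Therefore
\[\int\sum_{\tau\in N_{t,\varepsilon}}w_u(\tau)\,dt\leq3\sum_{w_f(\tau)>\varepsilon}\varepsilon\,w_u(\tau).\]
The terms on the right are dominated by the summable function $w_fw_u$, and so the sum tends to $0$ with $\varepsilon$.

Let $\D_0$ be a countable dense subset of $\D$ which contains $f$ and the characteristic functions of the vertices. There is a sequence $\varepsilon_i\to0$ such that, for almost every $t$, the sum of $w_u$ over $N_{t,\varepsilon_i}$ tends to $0$ for all $u\in\D_0$. Fix such a $t\in J$. Then the cocycles $N_{t,\varepsilon_i}$ leave every finite set, and the oscillation of each $u\in\D_0$ on their components tends to $0$.

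For large $i$ the set $b_{t,\varepsilon_i}$ contains exactly one edge of $\ell$. Choose a cap for each component of $N_{t,\varepsilon_i}$. The sum of these caps differs from $b_{t,\varepsilon_i}$ by the coboundary of a finite set, which has an even number of edges in $\ell$. So one of them, $c_i$ say, has an odd number of edges in $\ell$. On the vertices of $\delta c_i$ the function $f$ tends uniformly to $t$, while on $\ell$ it is bounded away from $t$. By (\ref{unif}) the sets $c_i\cap\ell$ lie in a fixed finite set. Hence a subsequence of the $c_i$ converges to a wall $L_t$ with a finite, odd number of edges in $\ell$.

For $u\in\D_0$ apply Lemma \ref{sob} to $c_i$, with $a_i$ a value of $u$ on $\delta c_i$ and with $\eta_i\to0$. The $a_i$ are bounded, since $L_t$ is infinite, and any limit point serves as $\lambda_{L_t}(u)$. In particular $\lambda_{L_t}(f)=t$. Finally, any $u\in\D$ is a limit, in norm and pointwise, of functions $u_j\in\D_0+\R$. The numbers $\lambda_{L_t}(u_j)$ are bounded, for the same reason, and any limit point serves as $\lambda_{L_t}(u)$.
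\end{proof}

\section{The first $L^2$-Betti number}

The bounded functions in $\D$ form an algebra. Let $G\cup Z$ be the corresponding (Royden) compactification of $G$. The boundary $Z$ is a compact Hausdorff $G$-space, and it is connected. For otherwise some $u\in\D$ would be near $0$ on one part of $Z$ and near $1$ on the rest, and $\delta\{u>\frac12\}$ would be a finite cocycle with both sides infinite.

A convergent wall $L=\delta A$ converges to a single point $z_L\in Z$. If $u\in\D$ is bounded and vanishes near $z_L$ then $u1_A\in\D$. Hence $1_A$ extends continuously to $Z\setminus\{z_L\}$, and divides it into two open sets, the \emph{sides} of $L$ in $Z$. The union of either side with $z_L$ is connected, since $Z$ is. We say that $L$ \emph{separates} two points if they lie in opposite sides. As usual for cut points, the points $z_L$ of the walls which separate $x$ from $y$ are linearly ordered: $z_L<z_{L'}$ if and only if $z_L$ is in the side of $L'$ containing $x$, and if and only if $z_{L'}$ is in the side of $L$ containing $y$.

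We shall pass from these cut points to a tree, following Bowditch's work on boundaries of hyperbolic groups \cite{Bo}. (For other uses of $\ell^p$-cocycles to decompose such boundaries see \cite{BK}.) We need Levitt's theorem \cite[Theorem 1]{Le}. Let a finitely presentable group act by homeomorphisms on an $\R$-tree $T$, with no global fixed point, and so that no element maps an arc properly into itself. Then it acts isometrically on an $\R$-tree $T_0$, with no global fixed point, and each subgroup which fixes an arc of $T_0$ fixes an arc of $T$.

\begin{theorem}\label{main}
Let $G$ be a finitely presentable $PD_n$-group, with $n\geq3$. If $\varphi(m)=O(m^\alpha)$ for some $\alpha<2$ then $\beta_1^{(2)}(G)=0$.
\end{theorem}

\begin{proof}
Suppose not. Lemma \ref{exist} gives walls $L_t$ for $t$ in an uncountable set $E\subseteq J$. The points $z_t=z_{L_t}$ are distinct, since $f$ tends to $t$ along $L_t$. Let $z_-$ and $z_+$ be accumulation points of the two ends of $\ell$. Each $L_t$ separates $z_-$ from $z_+$, and so $E$ acquires a linear order from the points $z_t$.

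Give $E$ the second countable topology of pointwise convergence of the sets $L_t$. If two convergent walls share an edge outside $K(u,s)$ then their limits for $u$ differ by at most $4s$, by (\ref{unif}). Hence $t\mapsto z_t$ is continuous, and the sets $\{t':z_{t'}<z_t\}$ form a strictly increasing family of open sets. Therefore the order embeds in $\R$. Being uncountable, it contains a subset of order type $\mathbb{Q}$. Let $\W$ be the countable set of all translates of the walls in this subset.

\emph{A dendrite.} For $x,y\in Z$ let $S(x,y)$ be the ordered set of points $z_L$, where $L\in\W$ separates $x$ from $y$. Write $x\sim y$ if $S(x,y)$ has no subset of order type $\mathbb{Q}$. This is an equivalence relation, since $S(x,z)\subseteq S(x,y)\cup S(y,z)\cup\{y\}$, and one part of any finite partition of $\mathbb{Q}$ contains a copy of $\mathbb{Q}$. If $x\not\sim y$, choose two points of a copy of $\mathbb{Q}$ in $S(x,y)$. The outer sides of their walls are neighbourhoods of $x$ and $y$, and no point of one is equivalent to a point of the other. So the relation is closed, and $D=Z/{\sim}$ is a compact connected Hausdorff space. It is not a point, since $z_-\not\sim z_+$.

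If $L\in\W$ separates $x$ from $y$ then $S(x,z_L)$ and $S(z_L,y)$ are contained in $S(x,y)$. Thus points on opposite sides of $L$ can be equivalent only if they are equivalent to $z_L$. Hence the sides of $L$ divide $D\setminus\{[z_L]\}$ into two open sets. Any two points of $D$ are separated in this way by infinitely many walls in $\W$, with distinct classes $[z_L]$. Since $\W$ is countable, $D$ is metrizable. Any two of its points are separated by a third, so it is a dendrite. Let $T$ be the complement of the set of endpoints of $D$. Then $T$ is an $\R$-tree, with respect to a convex metric on $D$, and $G$ acts on it by homeomorphisms.

\emph{No element $g\neq1$ maps an arc $I\subset T$ into itself.} Suppose that $gI\subseteq I$. Extend $I$ at both ends to an arc in $D$. Choose points $p_0\neq p_1$ of walls in $\W$ whose classes lie on this arc beyond one end of $I$, and points $q_0\neq q_1$ beyond the other. We claim that there is a finite set of edges $K$ which meets every convergent wall $L$ separating $\{p_0,p_1\}$ from $\{q_0,q_1\}$.

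Choose a bounded $u\in\D$ with $u(p_i)=i$. There is a ray in $X$ converging to $p_i$, inside the wall of $p_i$. We may assume that it avoids $K(u,\frac1{10})$ and that $|u-i|<\frac15$ on it. For one value of $i$ we have $|\lambda_L(u)-i|\geq\frac12$. By (\ref{unif}) that ray contains no edge of $L$, and so its initial vertex is on the same side of $L$ as $p_i$. The same argument applies to $q_0$ and $q_1$. Hence $L$ meets one of four fixed paths joining the initial vertices of these rays, which proves the claim.

Let $L,L'\in\W$ separate the endpoints of $I$, with $z_L\neq z_{L'}$. For each $k\geq0$ the walls $g^kL$ and $g^kL'$ separate the endpoints of the subarc $g^kI$, and so they separate $\{p_0,p_1\}$ from $\{q_0,q_1\}$. Hence $L$ and $L'$ both meet $g^{-k}K$. These sets have bounded diameter and leave every finite set, so the oscillation on them of each function in $\D$ tends to $0$. Therefore $z_L=z_{L'}$, a contradiction.

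\emph{There is no global fixed point.} Suppose that $G$ fixes $o\in T$. Choose $L=\delta A\in\W$ with $[z_L]\neq o$, where $A$ corresponds to the side not containing $o$. The set $\overline{A}\cap Z$ is connected, and its image lies in one component $\Delta$ of $D\setminus\{o\}$. Since $L$ is infinite, two of the oriented edges leaving $A$ are in the same orbit. So there is a $g\neq1$ and an edge from $A\cap gA$ to $A^*\cap gA^*$. By Lemma \ref{wall} the set $A\cap gA$ is infinite. It has an accumulation point in $Z$, and so $g\Delta=\Delta$. Any two arcs from $o$ into $\Delta$ have a common initial segment. Hence $g$ or $g^{-1}$ maps some such segment into itself, which we have excluded.

By Levitt's theorem $G$ acts isometrically on an $\R$-tree, with no global fixed point and with trivial arc stabilizers. By Lemma \ref{rips} it is virtually abelian. But then $\beta_1^{(2)}(G)=0$, a contradiction.
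\end{proof}

In particular, $\beta_1^{(2)}(G)=0$ if $G$ is finitely presentable and embeds in a hyperbolic group, by Theorem \ref{linear}.

\section{Combable groups and $4$-manifolds}

The group $G$ is \emph{combable} if there are paths $\sigma_x:\mathbb{N}\to G$, starting at $1$ and with steps of length at most $C$, such that $\sigma_x(j)=x$ for $j\geq Cd(1,x)$ and $d(\sigma_x(j),\sigma_y(j))\leq Cd(x,y)$ for all $x,y$ and $j$. Hyperbolic groups, automatic groups and groups which act properly and cocompactly on $CAT(0)$ spaces are combable. Combable groups are finitely presentable \cite{Ep}.

The next lemma is a simple case of the isoperimetric inequalities of Gromov and Wenger \cite{We}. We give Wenger's argument, in the form that we need.

\begin{lemma}\label{comb}
If $G$ is combable and $k\geq2$ then every $k$-cycle $z$ in $C_*$ bounds a chain of size at most $C|z|^{3/2}$.
\end{lemma}

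\begin{proof}
The maps $x\mapsto\sigma_x(j)$ are uniformly Lipschitz, and consecutive ones are uniformly close. By induction on the degree they extend to chain maps, and to homotopies between consecutive maps, which send each cell to a chain of bounded size near its image. We may take the first map to be $0$ in positive degrees. On cells within distance $r$ of $1$ we may take the maps to be the identity and the homotopies to be $0$ once $j\geq C(r+1)$. Adding the homotopies shows that a cycle $y$ of positive degree and diameter $r$ bounds a chain of size at most $C(r+1)|y|$, within distance $C(r+1)$ of $y$. On applying this to components we see that every $(k-1)$-cycle $y$ bounds a chain of size at most $C|y|^2$, within distance $C|y|$ of $y$.

Suppose that $z\neq0$. Scale the metric so that $k$-cells with a common face are within distance 1. Let $z_r$ be the part of $z$ within distance $r$ of one of its cells. Then $|\partial z_r|\leq C(|z_{r+1}|-|z_r|)$. Fix a small $\varepsilon>0$, and let $r\geq1$ be the largest integer with $|z_r|\geq\varepsilon r^2$. Since $|z_{2r}|<4\varepsilon r^2$ there is an $s$ with $r\leq s<2r$ and $|\partial z_s|\leq C\varepsilon r$. So $\partial z_s=\partial b$, where $|b|\leq C\varepsilon^2r^2\leq\varepsilon r^2/2$ if $\varepsilon$ is small enough.

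The cycle $z_s+b$ has size at most $5\varepsilon r^2$ and diameter at most $Cr$, and so bounds a chain of size at most $Cr^3$. The remaining cycle $z+z_s+b$ has size at most $|z|-\varepsilon r^2/2$. On repeating this we obtain radii $r_i$ with $\sum r_i^2\leq2|z|/\varepsilon$, and a chain bounded by $z$ of size at most $C\sum r_i^3\leq C|z|^{3/2}$.
\end{proof}

\begin{theorem}\label{singer}
If $G$ is a combable $PD_n$-group and $n\geq4$ then $\beta_1^{(2)}(G)=\beta_{n-1}^{(2)}(G)=0$. In particular, let $M$ be a closed aspherical $4$-manifold with combable fundamental group. Then $\beta_i^{(2)}(M)=0$ for $i\neq2$, and $\chi(M)\geq0$. If $M$ is oriented, with signature $\sigma(M)$, then $\chi(M)\geq|\sigma(M)|$.
\end{theorem}

\begin{proof}
Lemma \ref{comb}, with $k=n-2$, gives $\varphi(m)=O(m^{3/2})$. The first assertion follows from Theorem \ref{main} and Poincar\'e duality. Since $\pi_1(M)$ is infinite, $\beta_0^{(2)}(M)=\beta_4^{(2)}(M)=0$, and so $\chi(M)=\beta_2^{(2)}(M)$. Finally, $\sigma(M)$ is equal to the $L^2$-signature \cite{LS}, whose absolute value is at most $\beta_2^{(2)}(M)$.
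\end{proof}

Thus the universal cover of a closed Riemannian manifold of nonpositive curvature and dimension at least 4 has no nonzero $L^2$ harmonic 1-forms. For such 4-manifolds the inequality $\chi\geq0$ is classical, and follows from the Gauss--Bonnet formula. Theorem \ref{singer} gives it also for all closed locally $CAT(0)$ 4-manifolds, extending the cubical case of \cite{DO}, and for all closed aspherical 4-manifolds with hyperbolic fundamental group.

We have not settled Wall's question for arbitrary $PD_3$-groups, nor the Singer conjecture for arbitrary aspherical 4-manifolds. In each case the difficulty comes from walls which resemble flat planes. Such walls may cross, and functions in $\D$ need not converge along them. Can the isoperimetric hypothesis be removed from Theorem \ref{main}?

\begin{thebibliography}{99}

\bibitem{AL} D. Aldous and R. Lyons, Processes on unimodular random networks, Electron. J. Probab. 12 (2007), 1454--1508.

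\bibitem{BS} I. Benjamini and O. Schramm, Recurrence of distributional limits of finite planar graphs, Electron. J. Probab. 6 (2001), no. 23.

\bibitem{Be} M. Bestvina, Local homology properties of boundaries of groups, Michigan Math. J. 43 (1996), 123--139.

\bibitem{BF} M. Bestvina and M. Feighn, Stable actions of groups on real trees, Invent. Math. 121 (1995), 287--321.

\bibitem{BM} M. Bestvina and G. Mess, The boundary of negatively curved groups, J. Amer. Math. Soc. 4 (1991), 469--481.

\bibitem{BK} M. Bourdon and B. Kleiner, Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces, Groups Geom. Dyn. 9 (2015), 435--478.

\bibitem{Bo} B. H. Bowditch, Treelike structures arising from continua and convergence groups, Mem. Amer. Math. Soc. 139 (1999), no. 662.

\bibitem{CSZ} H.-D. Cao, Y. Shen and S. Zhu, The structure of stable minimal hypersurfaces in $\R^{n+1}$, Math. Res. Lett. 4 (1997), 637--644.

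\bibitem{Cr} J. Crisp, The decomposition of 3-dimensional Poincar\'e complexes, Comment. Math. Helv. 75 (2000), 232--246.

\bibitem{DO} M. W. Davis and B. Okun, Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups, Geom. Topol. 5 (2001), 7--74.

\bibitem{DX} H. Donnelly and F. Xavier, On the differential form spectrum of negatively curved Riemannian manifolds, Amer. J. Math. 106 (1984), 169--185.

\bibitem{Ep} D. B. A. Epstein et al., \emph{Word Processing in Groups}, Jones and Bartlett (1992).

\bibitem{Ge} S. M. Gersten, Subgroups of word hyperbolic groups in dimension 2, J. London Math. Soc. 54 (1996), 261--283.

\bibitem{Gr} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory, J. Differential Geom. 33 (1991), 263--292.

\bibitem{Gu} V. Guirardel, Actions of finitely generated groups on $\R$-trees, Ann. Inst. Fourier 58 (2008), 159--211.

\bibitem{Hi} J. A. Hillman, An indecomposable $PD_3$-complex: II, Algebr. Geom. Topol. 4 (2004), 1103--1109.

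\bibitem{Hu} T. Hutchcroft, Percolation on hyperbolic graphs, Geom. Funct. Anal. 29 (2019), 766--810.

\bibitem{IMM} G. Italiano, B. Martelli and M. Migliorini, Hyperbolic 5-manifolds that fiber over $S^1$, Invent. Math. 231 (2023), 1--38.

\bibitem{JR} W. Jaco and J. H. Rubinstein, PL minimal surfaces in 3-manifolds, J. Differential Geom. 27 (1988), 493--524.

\bibitem{KK} D. Kielak and P. Kropholler, Isoperimetric inequalities for Poincar\'e duality groups, Proc. Amer. Math. Soc. 149 (2021), 4685--4698.

\bibitem{Le} G. Levitt, Non-nesting actions on real trees, Bull. London Math. Soc. 30 (1998), 46--54.

\bibitem{LL} J. Lott and W. L\"uck, $L^2$-topological invariants of 3-manifolds, Invent. Math. 120 (1995), 15--60.

\bibitem{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer (2002).

\bibitem{LS} W. L\"uck and T. Schick, Various $L^2$-signatures and a topological $L^2$-signature theorem, in \emph{High-Dimensional Manifold Topology}, World Scientific (2003), 362--399.

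\bibitem{MO} L. Mosher and U. Oertel, Spaces which are not negatively curved, Comm. Anal. Geom. 6 (1998), 67--140.

\bibitem{OA} OpenAI, A modulus proof of Cannon's conjecture, preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem{Ro} J. Roe, Hyperbolic groups have finite asymptotic dimension, Proc. Amer. Math. Soc. 133 (2005), 2489--2490.

\bibitem{St} R. Strebel, A remark on subgroups of infinite index in Poincar\'e duality groups, Comment. Math. Helv. 52 (1977), 317--324.

\bibitem{Tu} V. G. Turaev, Three-dimensional Poincar\'e complexes: homotopy classification and splitting, Math. USSR-Sb. 67 (1990), 261--282.

\bibitem{Wa} C. T. C. Wall, Poincar\'e complexes: I, Ann. of Math. 86 (1967), 213--245.

\bibitem{We} S. Wenger, Isoperimetric inequalities of Euclidean type in metric spaces, Geom. Funct. Anal. 15 (2005), 534--554.

\end{thebibliography}

\end{document}
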